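\documentclass[11pt]{amsart}
\usepackage{amsfonts,amssymb}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\SA}{{\mathcal{A}}}
\newcommand{\SE}{{\mathcal{E}}}
\newcommand{\SG}{{\mathcal{G}}}
\newcommand{\SH}{{\mathcal{H}}}
\newcommand{\SK}{{\mathcal{K}}}
\newcommand{\SL}{{\mathcal{L}}}
\newcommand{\SM}{{\mathcal{M}}}
\newcommand{\SO}{{\mathcal{O}}}
\newcommand{\SP}{{\mathcal{P}}}
\newcommand{\SR}{{\mathcal{R}}}
\renewcommand{\SS}{{\mathcal{S}}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Proj}{\operatorname{Proj}}
\newcommand{\Tot}{\operatorname{Tot}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\pf}{\operatorname{pf}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\isom}{\cong}
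\newcommand{\too}{\longrightarrow}
\newcommand{\wt}{\widetilde}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\numberwithin{equation}{section}

\title[Topological rigidity of the Hitchin system]
{Topological rigidity of the moduli space of Higgs bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14H60, 14H70, 14D20, 14C34}

\begin{document}

\begin{abstract}
Let $\SM^{n,\xi}_X$ be the moduli space of stable Higgs bundles of rank
$n$ and fixed determinant $\xi$ on a curve $X$ of genus $g\geq2$, with
$\deg\xi$ prime to $n$. It is an algebraic integrable system with a
$\CC^*$ action. We prove that any algebraic integrable system with such
an action which is $S^1$-equivariantly homeomorphic to $\SM^{n,\xi}_X$
is the moduli space of Higgs bundles on a unique curve. This follows
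from a numerical criterion that characterizes Hitchin systems among
integrable systems.
\end{abstract}

\maketitle

\section{Introduction}

Torelli's theorem recovers a curve from its polarized Jacobian. It has
a companion, the Schottky problem, which asks how to recognize the
Jacobians among all polarized abelian varieties. Both questions make
sense for any moduli space attached to a curve.

Let $X$ be a smooth projective complex curve of genus $g\geq2$, let
$n\geq2$, and let $\xi$ be a line bundle whose degree $d$ is prime to
$n$. For the moduli space of stable bundles of rank $n$ and determinant
$\xi$, the Torelli theorem is in \cite{MN} and \cite{NR}. For the moduli
space $\SM^{n,\xi}_X$ of stable Higgs bundles $(E,\varphi)$ with
$\det E\isom\xi$ and $\varphi$ traceless, it is due to Biswas and
G\'omez \cite{BG}. Their theorem has been extended to other groups
\cite{BGH} and to parabolic bundles \cite{BGL}, and Baraglia \cite{Ba}
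has determined the automorphisms. In all of this work the variety is
known in advance to be a moduli space. Our subject is the second
question: how to recognize $\SM^{n,\xi}_X$ when no curve is given.

By a \textit{conical integrable system} we mean a smooth connected
variety $M$ of dimension $2N$, together with a $\CC^*$ action, an
algebraic symplectic form $\omega$ with $t^*\omega=t\omega$, and a
surjective projective equivariant morphism with connected fibers
$$
h:M\too B=\bigoplus_{i>0}B_i .
$$
Here $B$ is a vector space of dimension $N$, and $\CC^*$ acts on $B_i$
with weight $i$. An isomorphism of such systems is an equivariant
isomorphism of varieties that preserves $\omega$. It induces an
isomorphism of the bases, because $M$ and $B$ have the same global
functions. The basic example is $\SM^{n,\xi}_X$, with the scaling of
$\varphi$ and the Hitchin map to $\SH_X=\bigoplus_{i=2}^nH^0(X,K_X^i)$.

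As a manifold with an action of $S^1\subset\CC^*$, the space
$\SM^{n,\xi}_X$ depends only on $n$, $d$ and $g$. We prove that this
manifold carries no conical integrable systems other than Hitchin's.

\begin{theorem}
\label{main}
Let $n\geq2$ and $g\geq2$, and let $d$ be prime to $n$. Let $M$ be a
conical integrable system which is $S^1$-equivariantly homeomorphic to
$\SM^{n,\xi_0}_{X_0}$, where $X_0$ has genus $g$ and $\deg\xi_0=d$. Then
there is a curve $X$ of genus $g$, unique up to isomorphism, and an
isomorphism of conical integrable systems
$$
M\;\isom\;\SM^{n,\xi}_X,\qquad \deg\xi=d .
$$
\end{theorem}

The homeomorphism is not required to respect the symplectic forms or the
fibrations. It is used only to compute finitely many numerical
invariants, and Theorem \ref{criterion} says that these already
characterize the Hitchin system. Theorem \ref{main} is an analogue of
the theorem of Hirzebruch, Kodaira and Yau that a K\"ahler manifold
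homeomorphic to $\PP^N$ is isomorphic to $\PP^N$ \cite{HK}, \cite{Ya}.
It turns the injectivity statement of \cite{BG} into a classification.

\begin{corollary}
\label{cor}
The assignment $X\mapsto\SM^{n,\xi}_X$ is a bijection from isomorphism
classes of curves of genus $g$ to isomorphism classes of conical
integrable systems with the given underlying $S^1$-space. If one member
of a smooth connected family of conical integrable systems is some
$\SM^{n,\xi}_X$, then so is every member.
\end{corollary}

In a family over $S$ we require the map to $B\times S$ to be proper.

The closest earlier results that we know are those of Hurtubise
\cite{Hu} and Hurtubise and Markman \cite{HM}. They start from an
integrable system already given as a family of Jacobians or of Prym
varieties, and reconstruct a variety containing the curves. The inverse
problem for conical systems has also been raised in physics \cite{Ce}.
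We make essential use of the closed upward flows of Hausel and Hitchin
\cite{HH}, and of their multiplicity algebras \cite{Ha}. In those papers
the curve is given and these objects are computed. Here we go in the
opposite direction.

\medskip
\noindent\textbf{Outline of the proof.}
On $\SM^{n,\xi}_X$, the fixed component on which $\|\varphi\|^2$ is
largest is a curve. This is a topological property, so $M$ also has such
a fixed curve $F$ (Proposition \ref{transfer}). The set $W$ of points
attracted to $F$ is closed, and it cuts out a curve $C_b$ on each fiber
$A_b=h^{-1}(b)$. We obtain a finite cover $W\to F\times B$, about which
we know only some weights and degrees. The main task is to show that
$C_b$ is the curve of $k$-element subsets of the fibers of a spectral
curve, where $k\equiv\pm d \pmod n$.

First we show that the fiber of this cover over $F\times\{0\}$ is given
by semistable bundles on $F$ (Proposition \ref{semistable}). This
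provides the vanishing theorems that we need.

The cover depends on $B_n$ only through a linear system on $F$. Thus,
when $b$ moves in the direction of $B_n$, the curves $C_b$ are
hyperplane sections of a surface. The Radon transform then shows that
$H^1(A_b)\subset H^1(C_b)$ is all the cohomology of a local system with
finite monodromy (Proposition \ref{full}). We deduce that this monodromy
is a Weyl group. A determinant identifies it with the symmetric group
$\fS_n$, and this produces the spectral curves (Proposition
\ref{spectral}).

Finally, the class of $C_b$ in $A_b$ forces the spectral curves to
descend to a curve $X$ of genus $g$, and it determines $A_b$ within its
isogeny class. The resulting birational map from $M$ to $\SM^{n,\xi}_X$
is an isomorphism.

\section{Preliminaries}
\label{prelim}

Let $M$ be a conical integrable system. A function or form $f$ has
weight $j$ if $t^*f=t^jf$. The word ``general'' refers to a dense
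Zariski open set.

Contracting $\omega$ with the vector field of the action gives a
$1$-form $\lambda$ with $d\lambda=\omega$. An exact holomorphic form on
a projective manifold is zero. Hence a smooth fiber $A_b$ is Lagrangian,
and is a torsor under an abelian variety. For $u\in B=T_bB$, let
$\theta_u$ be the $1$-form on $A_b$ obtained by contracting $\omega$
with a lift of $u$. This identifies $B$ with $H^0(A_b,\Omega^1)$. We
write $H$ for the variation of Hodge structure with fibers
$H_b=H^1(A_b,\QQ)$. Its connection satisfies
$\nabla_u[\lambda]=[\theta_u]$.

We recall some facts about $\CC^*$ actions (see \cite[\S2]{HH}). The
components of the fixed locus are smooth and projective. For such a
component $F$, let $T_i\subset T_M|_F$ be the subbundle of weight $i$.
The form $\omega$ pairs $T_i$ with $T_{1-i}$, so $T_1=T^*_F$. The
\textit{attracting set}
$$
W=\{p\in M:\lim_{t\to0}tp\in F\}
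$$
is smooth, and the limit map $\pi:W\to F$ is locally isomorphic to
$\bigoplus_{i>0}T_i$, compatibly with the action. We denote its fibers
by $W_x$.

Suppose now that $F$ is a curve and that $W$ is closed. Then each
$W_x\to B$ is a proper map of affine spaces of dimension $N$. Therefore
$$
\rho=(\pi,h):W\too F\times B
$$
is finite and flat. Put $C_b=W\cap h^{-1}(b)$. For general $b$ this is a
smooth curve.

Let $x$ be a local coordinate on $F$, and $y$ the coordinate of weight
$1$ on $W_x$. A $1$-form of weight $1$ on $W$ can be written
$f(x)y\,dx+f'(x)\,dy$. For $\lambda$ we have $f'=0$, since $\lambda$
kills the vector field of the action, and $f$ has no zeros, since
$\omega$ pairs $T_0$ with $T_1$. So $\lambda|_W$ is a section of
$\pi^*K_F$, and it spans the space of sections of weight $1$. We regard
it as a multivalued $1$-form on $F$ depending on $b$. Then
\begin{equation}
\label{deriv}
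\theta_u|_{C_b}=\partial_u\lambda ,
\end{equation}
where the derivative is taken with the point of $F$ held fixed.

\begin{lemma}
\label{basic}
Assume moreover that $b_2(M)=1$.
\begin{enumerate}
\item The form $\int_{C_b}\alpha\wedge\alpha'$ on $H_b$ is a positive
multiple of the polarization. In particular $H_b\subset H^1(C_b,\QQ)$.
\item For general $b$ in a bounded subset of $B$ we have
$|u|\leq c\,\|\partial_u\lambda\|_{L^2(C_b)}$, with $c$ independent of
$u$ and $b$.
\item If $n\geq2$ and $B_n\neq0$, then $H$ has no nonzero flat section
over the open part of a general slice $b+B_n$ on which it is defined.
\end{enumerate}
\end{lemma}

\begin{proof}
By the global invariant cycle theorem \cite[4.1]{De}, the monodromy
invariants of $\bigwedge^2H$ come from $H^2(M,\QQ)$. So $H$ has only one
invariant alternating form up to scale, and (1) follows.

If $f$ is a linear function on $B$ and $v_f$ is its Hamiltonian vector
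field, then $\theta_u(v_f)=\pm f(u)$ at every point of $A_b$. Fix a
K\"ahler metric on $M$. As $h$ is proper, $|v_f|$ is bounded over
bounded sets, and the volume of $A_b$ is constant. Integrating over
$A_b$ bounds $|u|$ by a multiple of the Hodge norm of $\theta_u$. Now
(2) follows from (1) and (\ref{deriv}).

Over a dense open subset of $B$, the sections that are flat along the
slices form a local subsystem of $H$. It is a subvariation of Hodge
structure, by the theorem of the fixed part. It is $0$ or $H$, because
otherwise there would be two independent invariant alternating forms.
Suppose that it is $H$. On a general slice, $[\lambda]$ is then a
holomorphic function with values in a fixed polarized Hodge structure.
Since $\rho$ is finite and $\lambda$ has weight $1$, its norm at $b+u$
is $O(1+|u|^{1/n})$. Hence it extends to the whole slice and is
constant. This contradicts $\nabla_u[\lambda]=[\theta_u]\neq0$.
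\end{proof}

For a curve $C$ in an abelian torsor $A$, we denote by $\pf(A,C)$ the
absolute value of the Pfaffian of $\int_C\alpha\wedge\alpha'$ on
$H^1(A,\ZZ)$. Recall that passing to a sublattice multiplies a Pfaffian
by the index.

\section{The top fixed component}

Fix $n,g\geq2$, and an integer $k$ prime to $n$ with $1\leq k\leq n/2$.
Put
$$
N=(n^2-1)(g-1),\qquad m=\binom nk,\qquad \beta=\binom{n-2}{k-1}.
$$
Let $\epsilon_i=1$ for $1\leq i\leq k$, let $\epsilon_i=-1$ for
$n-k<i\leq n$, and let $\epsilon_i=0$ otherwise. We say that a conical
integrable system is \textit{of type} $(n,k,g)$ if the following hold.
\begin{enumerate}
\item[(a)] $b_2(M)=1$, $\dim B_i=(2i-1)(g-1)$ for $2\leq i\leq n$, and
the other $B_i$ vanish.
\item[(b)] Some fixed component $F$ is a curve with closed attracting
set, and $\kappa:=\deg K_F$ equals $n^{2g}(2g-2)$.
\item[(c)] On $F$ we have $\rk T_i=\dim B_i+\epsilon_i$ and
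$\deg T_i=i\epsilon_i\kappa$ for all $i\geq1$.
\item[(d)] $\pf(A_b,C_b)=\beta^N\,n^{2g(N-1)+g}$ for general $b$.
\end{enumerate}

\begin{theorem}
\label{criterion}
Let $d\equiv\pm k\pmod n$. A conical integrable system is of type
$(n,k,g)$ if and only if it is isomorphic to $\SM^{n,\xi}_X$ for a curve
$X$ of genus $g$ and a line bundle $\xi$ of degree $d$.
\end{theorem}

This will be proved in Section \ref{final}. The present section reduces
Theorem \ref{main} to it.

\begin{proposition}
\label{transfer}
A conical integrable system which is $S^1$-equivariantly homeomorphic to
$\SM^{n,\xi}_X$, with $\deg\xi\equiv\pm k\pmod n$, is of type $(n,k,g)$.
\end{proposition}

We begin with the moduli space itself. Let $F_X\to X$ be the \'etale
cover with group $H_1(X,\ZZ/n)$. Let $W_X\to F_X\times\SH_X$ be the
finite normal cover whose points over a general $(x,a)$ are the
$k$-element sets of roots of $y^n+a_2(x)y^{n-2}+\dots+a_n(x)$.

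For $v\in\CC^n$ and $I\subset\{1,\dots,n\}$ write
$v_I=\sum_{i\in I}v_i$. Expanding the squares gives
\begin{equation}
\label{beta}
\sum_{|I|=k}|v_I|^2=\beta\sum_i|v_i|^2
\qquad\text{if }\sum_iv_i=0 .
\end{equation}
Let $p:X_a\to X$ be a general spectral curve. It has no intermediate
\'etale cover, so $p^*H^1(X,\ZZ)$ is a primitive sublattice of the
unimodular lattice $H^1(X_a,\ZZ)$. Its Pfaffian is $n^g$. Hence its
orthogonal complement $\Lambda_a$, of rank $2N$, has Pfaffian $n^g$ too.

\begin{lemma}
\label{hitchin}
The system $\SM=\SM^{n,\xi}_X$ is of type $(n,k,g)$, where $F$ is the
unique fixed component on which $\|\varphi\|^2$ is largest. Moreover
$F\isom F_X$ and $W\isom W_X$.
\end{lemma}

\begin{proof}
The cotangent bundle of the moduli space of stable bundles is open in
$\SM$, with complement of codimension at least two \cite{Hi1},
\cite{Hi2}. So $b_2(\SM)=1$ and $\Pic\SM=\ZZ$, and (a) holds.

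At a fixed point we have $E=\bigoplus E_a$ with
$\varphi(E_a)\subset E_{a+1}\otimes K_X$ \cite[Lemma 4.1]{Si}. Put
$\deg_0=\deg-\frac dn\rk$. The self-duality equations show that
$\|\varphi\|^2$ is a fixed positive multiple of
$\mu=-\sum a\deg_0E_a$.

We bound $\mu$ by a case of the Arakelov--Milnor inequality \cite{BCGT},
whose proof we recall. Let $V_\bullet$ be the saturated weight
filtration of the nilpotent map $\varphi$. The subbundles
$\bigoplus_aV_{c-2a}E_a$ are $\varphi$-invariant, so they have
$\deg_0\leq0$. Summing over $c$ gives
$\sum(w+2a)\deg_0\Gr_wE_a\geq0$. As $\varphi^w$ embeds $\Gr_wE$ in
$\Gr_{-w}E\otimes K_X^w$, we get
$$
\mu\leq\tfrac12\sum_ww\deg_0\Gr_wE\leq(g-1)\sum_{w>0}w^2\rk\Gr_wE
=(g-1)\sum_\alpha\frac{n_\alpha^3-n_\alpha}6,
$$
where the $n_\alpha$ are the sizes of the generic Jordan blocks. Put
$\mu_0=(g-1)(n^3-n)/6$. If there are several blocks, then
$\mu\leq\mu_0-n(n-1)/2$.

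If there is one block, then $E_0,\dots,E_{n-1}$ are line bundles. If
$E_{a-1}\to E_a\otimes K_X$ has $m_a$ zeros, then
$$
\mu=\mu_0-\tfrac12\sum m_a\,a(n-a),\qquad \sum am_a\equiv-d\pmod n .
$$
The function $a(n-a)$ is strictly subadditive on nonzero classes modulo
$n$. So $\mu$ is largest exactly when there is a single zero $x$, at the
index $k'\equiv-d$, and then $\mu=\mu_0-k(n-k)/2$. These Higgs bundles
are stable, since for $0<l<n$
$$
\deg_0(E_l\oplus\dots\oplus E_{n-1})
=\frac{\min(l,k')(n-\max(l,k'))}n-l(n-l)(g-1)<0 .
$$
They are parametrized by the pairs $(E_0,x)$ with
$E_0^n((n-k')x)\isom\xi\otimes K_X^{n(n-1)/2}$. As $k'$ is prime to $n$,
this curve is $F_X$.

The bundle $T_i$ is the first hypercohomology of
$\mathrm{End}_{-i}\to\mathrm{End}_{1-i}\otimes K_X$, where
$\mathrm{End}_j$ denotes traceless endomorphisms of degree $j$. For
$1\leq i\leq n$ the bundle $\mathrm{End}_{-i}$ has $n-i$ summands. Of
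these, $\nu_i=\min(i,k,n-i)$ are $K_X^i(-x)$ and the rest are $K_X^i$.
So in the Grothendieck group of $F$,
$$
[T_i]=[B_i\otimes\SO_F]+(\nu_i-\nu_{i-1})[K_F^i]
=[B_i\otimes\SO_F]+\epsilon_i[K_F^i].
$$
This proves (c).

By \cite[\S4]{HH} the points of $F$ are very stable, so $W$ is closed,
and the fibers of $W\to F$ are Hecke transforms of Hitchin sections.
Over a general $a\in\SH_X$, the points attracted to $(E_0,x)$ are the
line bundles $p^*E_0\otimes\SO(I)$ on $X_a$, where $I\subset p^{-1}(x)$
has $n-k'$ elements. Taking complements if $n-k'\neq k$, we get
$W\isom W_X$.

The quotient of $A_a$ by the $n$-torsion of $\Pic^0X$ is a component of
$\Pic X_a/p^*\Pic^0X$. So $\Lambda_a$ is a sublattice of $H^1(A_a,\ZZ)$
of index $n^{2g}$. By (\ref{beta}), the form $\int_{C_a}$ on $\Lambda_a$
is $n^{2g}\beta$ times the intersection form of $X_a$. Hence
$n^{2g}\pf(A_a,C_a)=(n^{2g}\beta)^Nn^g$, which is (d).
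\end{proof}

\begin{proof}[Proof of Proposition \ref{transfer}]
We show that each condition passes from $\SM$ to $M$. Clearly
$b_2(M)=1$, and the fixed components correspond. A superscript $(j)$
will denote the fixed locus of the $j$-th roots of unity.

\textit{Ranks and degrees.} The dimensions of the $M^{(j)}$ along a
fixed component determine $\rk T_j+\rk T_{-j}=\rk T_j+\rk T_{j+1}$ for
all $j\geq1$, and hence all the ranks. Let $F$ be the curve that
corresponds to $F_X$, and let $s$ generate $H^2(BS^1)$. The equivariant
Euler class of $F$ in $M^{(j)}$ is the restriction of a Thom class, so
it is a topological invariant up to sign. It is a monomial in $s$ times
$$
1+s^{-1}\sum_{j\mid i,\ i\neq0}c_1(T_i)/i .
$$
These classes determine $c_1(T_j)+c_1(T_{j+1})$ for all $j\geq1$, and
hence each $c_1(T_j)$. So the relations
$c_1(T_i)=i\epsilon_ic_1(T_1)$ hold on $M$.

\textit{The set $W$ is closed.} Embed $M$ equivariantly in a projective
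space. Each fixed component lies in a weight space, and this defines a
function on the set of components. It is the restriction of a class in
$H^2_{S^1}(M,\mathbb{R})$, a space of dimension two. The same holds for
the moment map $\mu$ on $\SM$. Both functions have their unique minimum
on the component without negative weights. So one is an increasing
affine function of the other, and $F$ is the unique component of largest
weight. Then $W$ is defined in $M$ by the vanishing of the coordinates
of smaller weight.

\textit{The weights of $B$.} Over the smooth locus, $\omega$ and an
ample class identify $R^ph_*\SO_M$ with $\Omega^p_B$, with a shift of
the weights by $p$. By Matsushita's theorem \cite{Ma} this isomorphism
extends over $B$; see \cite{Sc} for noncompact $M$. So the equivariant
Euler characteristic of $\SO_M$ is
$$
\chi(t)=\prod_i\Big(\frac{1-t^{i-1}}{1-t^i}\Big)^{\dim B_i}.
$$
Since $\omega^N$ is a volume form of weight $N$, the fixed point formula
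expresses $\chi(e^s)$, up to a factor $e^{\pm Ns/2}$, as the localized
integral over $M$ of the equivariant $\hat A$-class. This integral is an
invariant of equivariant homeomorphism up to sign. Indeed, the Euler
classes of the fixed components are invariant, and so are the rational
equivariant Pontryagin classes, by Novikov's theorem \cite{No} applied
to the manifolds $M\times_{S^1}S^{2l+1}$. Thus $M$ and $\SM$ have the
same $\chi(t)$ up to sign. It is nonzero, so $B_1=0$, and then it
determines every $\dim B_i$. This proves (a), (b) and (c).

\textit{The Pfaffian.} Let $\Theta$ generate $H^2(M,\QQ)$. By Lemma
\ref{basic}(1),
$$
\pf(A_b,C_b)=N!\,\big|(\Theta\cdot C_b/N)^N/(\Theta^N\cdot A_b)\big| .
$$
By (c) the degree of $\rho$ is $m$, so
$\Theta\cdot C_b=m\,\Theta\cdot F$. Also $\Theta^N\cdot A_b$ is the
product of $\prod(is)^{\dim B_i}$ and the localized integral of the
$N$-th power of an equivariant lift of $\Theta$. Both numbers are
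therefore the same for $M$ and $\SM$, up to sign.
\end{proof}

From now on $M$ is an arbitrary conical integrable system of type
$(n,k,g)$.

\section{The multiplicity algebra}

Let $R=\bigoplus R_j$ be the restriction of $\rho_*\SO_W$ to
$F\times\{0\}$, graded by weight. It is a vector bundle on $F$, whose
fibers are the multiplicity algebras of \cite{Ha}. By (c), its Hilbert
series is the Gaussian binomial coefficient
\begin{equation}
\label{gauss}
\sum_j(\rk R_j)t^j=\prod_i(1-t^i)^{-\epsilon_i}.
\end{equation}
The proof of the next result rests on the fact that this polynomial has
no repeated roots.

\begin{proposition}
\label{semistable}
The bundle $R_j$ is semistable of slope $-j\kappa$.
\end{proposition}

\begin{proof}
In this proof we tensor the part of weight $i$ of every graded algebra
with $K_F^i$. We must then show that $R_j$ is semistable of degree zero.

Call a sheaf $\SP$ of graded $\SO_F$-algebras \textit{polynomial} if it
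is locally a polynomial algebra on $r$ generators of positive weights.
Let $\eta$ be the rational divisor class $\SO(1)$ on $\Proj\SP$, and $f$
the class of a fiber. Computing the ranks and degrees of the $\SP_i$
gives
\begin{equation}
\label{height}
\frac{\eta^r}{\eta^{r-1}\cdot f}=\sum_i\frac1i\deg(\SP_+/\SP_+^2)_i .
\end{equation}
The left side is unchanged by a finite graded extension of such
algebras.

The algebra $\SS=\pi_*\SO_W$ is polynomial, with generators
$T_i^*\otimes K_F^i$, and $R$ is its quotient by the relations
$B_i^*\otimes K_F^i$. Let $P_i$ and $Q_i$ be the kernel and cokernel of
the linear part
$$
l_i:B_i^*\otimes K_F^i\too T_i^*\otimes K_F^i .
$$
By (c) these two bundles have equal degrees, so $\deg P_i=\deg Q_i$. We
claim that $P_j$ is zero or a line bundle of degree zero, and that $Q_j$
is a semistable vector bundle of degree zero.

The map $W_x^{(j)}\to B^{(j)}$ is finite, and its image has codimension
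$$
-\sum_{j\mid i}\epsilon_i=\Big\lfloor\frac nj\Big\rfloor
-\Big\lfloor\frac kj\Big\rfloor-\Big\lfloor\frac{n-k}j\Big\rfloor\leq1 .
$$
Functions of weight $j$ on $W_x^{(j)}$ are linear, so $\ker l_j(x)$
vanishes on this image. Hence $\dim\ker l_j(x)\leq1$ for every $x$. If
$P_j\neq0$, it follows that $l_j$ has constant rank, and that $W^{(j)}$
maps finitely onto the subbundle of $F\times B^{(j)}$ defined by $P_j$.
Applying (\ref{height}) to both gives $\deg P_j=0$. So $\deg Q_j=0$ in
all cases.

It remains to show that every nonzero locally free quotient $Q$ of $Q_j$
has $\deg Q\geq0$; this also excludes torsion in $Q_j$. By descending
induction we may assume the claim for all $i>j$. Let $\SA$ be the
quotient of $R$ by the ideal generated by the kernel of $R_j\to Q$ and
by the $R_i$ with $j\nmid i$. Then $\SA_+/\SA_+^2$ is the sum of the
vector bundles $Q,Q_{2j},Q_{3j},\dots$.

There is a polynomial algebra $\SP$ with a surjection $\SP\to\SA$ which
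is bijective on generators. We construct it one weight at a time. In
weight $i$, the part already built surjects onto $(\SA_+^2)_i$. The
class of the extension
$$
0\too(\SA_+^2)_i\too\SA_i\too Q_i\too0
$$
lifts along this surjection, because $H^1$ is right exact on a curve. We
adjoin the lifted extension as $\SP_i$.

Let $J$ be the kernel of $\SP\to\SA$. For a polynomial presentation
$\SA=\SP'/J'$, the kernel of $J'/\SP'_+J'\to\SP'_+/\SP'^{\,2}_+$ does
not depend on the presentation: it is the first Andr\'e--Quillen
homology of $\SA$ with coefficients in $\SO_F$. For $\SP$ it is
$J/\SP_+J$. Compare this with the presentation inherited from $\SS$,
whose generators are $Q$ and the $T_i^*\otimes K_F^i$, and whose
relations are the $B_i^*\otimes K_F^i$, for $i=2j,3j,\dots$. We find
that $(J/\SP_+J)_i$ is a quotient of $P_i$.

Let $Y\subset\Proj\SP$ be an irreducible curve. As $\Proj\SA$ is empty,
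there is a smallest $i$ such that $J_i$ does not vanish on $Y$. On a
finite cover of $Y$ we get a nonzero map $P_i\to\SO(i)$, so
$\eta\cdot Y\geq0$. Thus $\eta$ is nef, and $\eta^r\geq0$ by Kleiman's
theorem. The right side of (\ref{height}) is $(\deg Q)/j$, so the claim
is proved.

Now $R_j$ is filtered by quotients of sums of tensor products of the
$Q_i$. These products are semistable of degree zero, so $R_j$ has no
quotient of negative degree. The Koszul resolution of $R$ and the
equalities $\deg P_i=\deg Q_i=0$ give $\deg R_j=0$.
\end{proof}

In particular $H^0(F,R)=\CC$. By semicontinuity and the $\CC^*$ action,
all the curves $C_b$ are connected.

\section{Radon transform}

Write $B=B'\oplus B_n$. Since $n$ is the largest weight of $W$, the
bundle $T_n$ acts on $W$ by translations. The map $h$ is equivariant
through $dh:T_n\to B_n\otimes\SO_F$, which is injective on every fiber
because $\rho$ is finite. By (c) its cokernel $L_F$ is a line bundle of
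degree $n\kappa$. Thus $\rho$ and $\lambda$ are pulled back from a
finite flat cover
$$
W/T_n\too B'\times\Tot(L_F).
$$
If $u\in B_n$ gives the zero section of $L_F$, then
$\partial_u\lambda=0$, so $u=0$ by Lemma \ref{basic}. Hence
$B_n\subset H^0(F,L_F)$ is a linear system without base points.

Let $q:F\to Z$ be the map to the normalization of the image of $F$ under
this linear system, and write $L_F=q^*L$. Put $e=\deg q$ and $D=\deg L$.
Then
\begin{equation}
\label{degrees}
eD=n\kappa,\qquad D\geq\dim B_n-1\geq(2n-2)(g-1).
\end{equation}
In particular $D>n$, unless $n=g=D=2$.

Let $S=\Tot(L)$, with fiber coordinate $z$. By a \textit{$z$-line} we
mean a fiber of $B'\times S\to B'\times Z$. Let $\SR$ be the direct
image of the constant sheaf $\QQ$ under $W/T_n\to B'\times S$, over the
locus where this map is \'etale. A point $b=(b',b_n)$ defines the copy
$z=b_n$ of $Z$ in $\{b'\}\times S$. We write $\SK_b$ for the restriction
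of a local system $\SK$ to this curve. For general $b$ we have
$H^1(C_b,\QQ)=IH^1(Z,\SR_b)$.

The use of the Radon transform in the following lemma is in the spirit
of Katz \cite{Ka}.

\begin{lemma}
\label{radon}
There is a local subsystem $\SL\subset\SR$, without invariants on a
general $z$-line $\ell_0$, such that for general $b$
$$
IH^1(Z,\SL_b)=H_b\oplus H'_b,\qquad
\dim H'_b\leq\dim IH^1(\PP^1,\SL|_{\ell_0}).
$$
\end{lemma}

\begin{proof}
Fix a general $b'$. The sections $z$ and $B_n$ map $S$ birationally to a
surface in a projective space of dimension $\dim B_n\geq3$, and the
curves $z=b_n$ are hyperplane sections. Brylinski's theorem says that
the Radon transform is an equivalence between perverse sheaves on a
projective space and on its dual, both taken modulo constant sheaves
(\cite[\S5]{Br}; see also \cite{Be}).

We apply it to the intersection complex of a simple constituent $\SK$ of
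$\SR\otimes\CC$ on $\{b'\}\times S$. The spaces $IH^1(Z,\SK_b)$ form a
semisimple local system on an open subset of $B_n$. By the theorem it is
the sum of a constant system and a system $\Var\SK$ which is either
zero, or simple and nonconstant. Moreover, $\Var$ is fully faithful on
those $\SK$ with $\Var\SK\neq0$.

By Lemma \ref{basic}(3), the restriction of $H$ to $b'+B_n$ has no
constant part. So it equals $\Var\SL_{b'}$ for a unique subsystem
$\SL_{b'}$ all of whose constituents have $\Var\neq0$. By uniqueness
$\SL_{b'}$ is defined over $\QQ$. Over a dense open subset of $B'$ all
the spaces and local systems involved are topologically locally trivial.
So, again by uniqueness, the $\SL_{b'}$ fit together to a subsystem
$\SL\subset\SR$. A constituent of $\SL_{b'}$ with invariants on a
general $z$-line would be pulled back from $Z$, and would have $\Var=0$.
Hence there is none.

We take for $H'_b$ the constant part. By the global invariant cycle
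theorem it comes from the first cohomology of a smooth projective model
of the cover of $\{b'\}\times S$. Let $S^\circ\subset S$ be a small
Zariski open set. As $\SL$ has no invariants on $\ell_0$, the Leray
spectral sequence shows that
$H^1(S^\circ,\SL)\to H^1(\ell_0\cap S^\circ,\SL)$ is injective. Classes
coming from the projective model are sent into
$IH^1(\PP^1,\SL|_{\ell_0})$, and this gives the bound.
\end{proof}

Let $\rho_Z:W\to Z\times B$ be the natural map. The sections of
$\rho_{Z*}\SO_W$ are the locally bounded sections of $\SR\otimes\SO$. So
the orthogonal projection of $\SR$ onto $\SL$ defines direct summands
$$
\SG\subset\rho_{Z*}\SO_W,\qquad
\SE=\SG^*\otimes K_Z\subset\rho_{Z*}\,\omega_{W/B}.
$$
They are equivariant vector bundles on all of $Z\times B$, pulled back
from $B'\times S$. For general $b$, the space $H^0(Z,\SE|_b)$ is the
$(1,0)$ part of $IH^1(Z,\SL_b)$. On $Z\times\{0\}$ we have
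$\SG=\bigoplus\SG_j$, where $\SG_j$ is a summand of $q_*R_j$. Here
$\SG_0=0$, because $\SL$ has no invariants on $z$-lines. Put
$\SE_j=\SG_j^*\otimes K_Z$.

\begin{lemma}
\label{vanishing}
For $p\in Z$ we have $H^1(Z,\SE_j(-ap))=0$ if $0\leq a<jD/n$, and also
if $a=1$. In particular
$h^0(\SE_j)\geq(\lceil jD/n\rceil-1)\rk\SE_j$.
\end{lemma}

\begin{proof}
The dual group is $H^0(\SG_j(ap))\subset H^0(F,R_j\otimes q^*\SO(ap))$.
By Proposition \ref{semistable} it vanishes when $ae<j\kappa$, that is,
when $a<jD/n$. This includes $a=1$ unless $n=g=D=2$.

In that case $Z=\PP^1$, $j=1$, and $W/T_2=\Tot(K_F)$. The line bundle
$R_1\otimes q^*\SO(p)$ has degree zero. So a nonzero section of
$\SG_1(p)$ is a linear coordinate on every fiber of $\Tot(K_F)$, and its
square is a constant multiple of $z$. Then $\SL$ contains the rank one
local system of $\sqrt z$. This has $\Var=0$, since a double cover of
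$\PP^1$ with two branch points is rational. That contradicts the
construction of $\SL$.
\end{proof}

Let $\pr:Z\times B\to B$ be the projection. By semicontinuity and
equivariance, $R^1\pr_*\SE$ and $R^1\pr_*\SE(-p)$ vanish. So $\pr_*\SE$
is a vector bundle, its fiber at $0$ is $\bigoplus H^0(\SE_j)$, and it
generates $\SE$. By (\ref{deriv}) and Lemma \ref{radon} we have a
homomorphism
$$
\vartheta:T_B\too\pr_*\SE,\qquad u\longmapsto\partial_u\lambda .
$$
It is regular, since up to sign $\vartheta(u)$ is given by the top form
$\omega\wedge h^*(\iota_u\mathrm{vol}_B)$ on $W$. At the origin it sends
$B_{j+1}$ to $H^0(\SE_j)$.

Let $\ell=\rk\SL$. For general $x\in Z$, choose a homogeneous basis
$g_1,\dots,g_\ell$ of $\SG$ on $B'\times S_x$, of weights
$j_1,\dots,j_\ell$. Let $\Delta(b',z)$ be its Gram determinant for the
trace form. Consider a prime divisor along which $\SL$ has local
monodromy $\sigma$, with eigenvalues $e^{2\pi i\alpha}$,
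$0\leq\alpha<1$. The order of $\Delta$ along it is $2\sum\alpha$. As
$\SL$ is rational, this order equals $\rk(1-\sigma)$.

\begin{proposition}
\label{full}
The map $\vartheta$ is an isomorphism. All the $j_a$ are smaller than
$n$, and $\deg_z\Delta=\ell$.
\end{proposition}

\begin{proof}
A local section of $\pr_*\SE$ is a holomorphic top form on $W$, so its
$L^2$ norm on $C_b$ is a locally square integrable function of $b$. Its
orthogonal projection to $H^{1,0}$ is $\vartheta(u)$ for a vector field
$u$ which is holomorphic outside a hypersurface. By Lemma
\ref{basic}(2), $u$ is locally square integrable, so it extends
holomorphically. Thus $\vartheta$ has a left inverse, and is injective
on the fiber at $0$.

Let $2c=\dim H'_b$, so that $\pr_*\SE$ has rank $N+c$. Since $B_{j+1}=0$
for $j\geq n$, Lemma \ref{vanishing} gives
\begin{equation}
\label{lower}
c\geq\sum_{j_a\geq n}\big(\lceil j_aD/n\rceil-1\big).
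\end{equation}
On the other hand, computing an Euler characteristic on a general
$z$-line gives $\dim IH^1(\PP^1,\SL|_{\ell_0})\leq\deg_z\Delta-\ell$.
The entry $(a,a')$ of the Gram matrix has $z$-degree at most
$\lfloor(j_a+j_{a'})/n\rfloor\leq
\lfloor j_a/n\rfloor+\lfloor j_{a'}/n\rfloor+1$. So by Lemma
\ref{radon},
\begin{equation}
\label{upper}
2c\leq\deg_z\Delta-\ell\leq2\sum_a\lfloor j_a/n\rfloor .
\end{equation}
If $D\geq3$, then (\ref{lower}) and (\ref{upper}) force $j_a<n$ for all
$a$. If $D=2$, then $n=2$ and all the $j_a$ equal $1$. Now (\ref{upper})
gives $c=0$ and $\deg_z\Delta=\ell$.
\end{proof}

It follows that the sections $\partial_u\lambda$ generate $\SE$ at every
point of $Z\times B$.

\section{Spectral curves}

\begin{lemma}
\label{exponents}
We have $H^0(Z,L)=B_n$ and $H^1(Z,L)=0$. The weights $j_a$ are
$1,2,\dots,n-1$, each occurring once, except that for $n=4$ the weight
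$2$ might be repeated. The polynomial $\Delta$ is monic in $z$, up to a
constant.
\end{lemma}

\begin{proof}
The bundle $\SE_j$ is generated by $H^0(\SE_j)=B_{j+1}$. So its rank
$r_j$ is positive for $1\leq j\leq n-1$. For $u\in B_n$ we have
$\partial_u\lambda=u\,\partial_z\lambda$. Hence
$B_n\otimes\SO_Z\to\SE_{n-1}$ factors through $L$, and
$\SE_{n-1}\isom L$. This gives the first assertion and $r_{n-1}=1$.

Suppose that $r_j\geq2$, with $n/2\leq j\leq n-2$. By Lemma
\ref{vanishing} and (\ref{degrees}),
$$
(2j+1)(g-1)\geq2(jD/n-1)\geq4j(g-1)(n-1)/n-2 .
$$
Therefore $2j(n-2)\leq3n$, which leaves only $n=4$, $j=2$. In particular
$r_j=1$ for $j>n/2$.

The entries of the Gram matrix are at most linear in $z$, and
$\deg_z\Delta=\ell$. So there is a permutation $a\mapsto a'$ with
$j_a+j_{a'}\geq n$ for all $a$. For $i<n/2$ this gives
$$
r_1+\dots+r_i\leq r_{n-i}+\dots+r_{n-1}=i,
$$
and hence $r_i=1$. Finally, $\Delta$ has weight $2\sum j_a=n\ell$, so
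the coefficient of $z^\ell$ is constant.
\end{proof}

Let $\ft$ be a fiber of $\SL$, and let $G\subset\mathrm{GL}(\ft)$ be the
monodromy group of $\SL$ on $B'\times S_x$, for general $x\in Z$. After
trivializing $K_Z$ at $x$, the form $\lambda$ is a section of $\SG$,
that is, a multivalued map $B\to\ft\otimes\CC$. In the next proof, $z$
plays the role that the invariant of top degree has in Saito's
theory of discriminants \cite{Sa}.

\begin{lemma}
\label{weyl}
The group $G$ is $\fS_n$, acting on $\ft=\{v\in\QQ^n:\sum v_i=0\}$. If
$\lambda=(\lambda_1,\dots,\lambda_n)$, then the power sums
$p_j=\sum\lambda_i^j$, for $2\leq j\leq n$, are part of a homogeneous
coordinate system on $B$.
\end{lemma}

\begin{proof}
Consider a general point of a branch divisor, with local monodromy
$\sigma$. There the module $\SG^*/\SG$ needs $\rk(1-\sigma)$ generators.
It is generated by the derivatives of $\lambda$. The derivatives along
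the divisor are bounded, so they lie in $\SG$. Hence
$\rk(1-\sigma)\leq1$. Being rational, a nontrivial $\sigma$ is a
reflection, and $\Delta$ is reduced.

As $\Delta$ is monic, the fundamental group of its complement is
generated by the loops in a general $z$-line. So $G$ is generated by
$\ell$ reflections $s_1,\dots,s_\ell$, whose product $w$ is the
monodromy along the circle $b'=0$, $|z|=1$. This circle is traced by the
action of $S^1$ as $t$ runs from $1$ to $\zeta=e^{2\pi i/n}$. Therefore
the values of the $g_a$ at $(0,1)$ are eigenvectors of $w$, and, for one
of the two orientations, the eigenvalues are $\zeta^{j_a}$.

The representation $\ft\otimes\CC$ is irreducible. Indeed, a
decomposition of it would decompose the graded module $\SG$ over $x$.
Since $r_1=1$, the section $\lambda$ would lie in one summand, and so
would its derivatives. Hence $G$ is the Weyl group of a reduced
irreducible root system of rank $\ell$.

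Every reflection of $G$ is conjugate to some $s_a$, as one sees in the
abelianization. So the roots $\alpha_a$ of the $s_a$ are a basis of the
root lattice, and their coroots are a basis of the coroot lattice. Thus
$$
\det(1-s_1\cdots s_\ell)=\det\langle\alpha_a,\alpha_{a'}^\vee\rangle
$$
is the index of connection. By the tables in \cite{Bo}, it is at most
$\ell+1$, with equality only for $A_\ell$. By Lemma \ref{exponents} we
have $\ell=n-1+r$ and $\det(1-w)=2^rn$, where $r\geq0$ counts the
repetitions of a weight. So $2^rn\leq n+r$. Hence $r=0$, and the type is
$A_{n-1}$.

For $1\leq j\leq n-1$, the projection of
$(\lambda_1^j,\dots,\lambda_n^j)$ to $\ft\otimes\CC$ is a section of
$\SG$ of weight $j$. These sections are generically independent, because
the map $\lambda$ is dominant. Their weights are the $j_a$, so they form
a basis. Pairing them with $\partial_u\lambda$ gives nonzero multiples
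of the $\partial_up_{j+1}$. As the $\partial_u\lambda$ generate $\SG^*$,
the differentials $dp_2,\dots,dp_n$ are independent at $0$.
\end{proof}

The monodromy of $\SL$ on all of $B'\times S$ normalizes $\fS_n$ and is
finite, so it lies in $\pm\fS_n$. Its image in $\pm\fS_n/\fS_n$ defines
a connected cover $X\to Z$ of degree $1$ or $2$, possibly ramified. The
degree is $1$ if $n=2$. The coefficients of
\begin{equation}
\label{charpoly}
\prod_i(y-\lambda_i)=y^n+a_2y^{n-2}+\dots+a_n
\end{equation}
are meromorphic differentials on $X$, depending polynomially on $b$.

\begin{proposition}
\label{spectral}
The map $q$ factors through $X$, and the $a_i$ define an equivariant
morphism
$$
a:B\too\bigoplus_{i=2}^nH^0(F,K_F^i)
$$
whose differential at $0$ is injective. The variety $W$ is the finite
normal cover of $F\times B$ given by the $k$-element sets $I$ of roots
of \textup{(\ref{charpoly})}. After multiplying all the $\lambda_i$ by a
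constant, $\lambda|_W=\lambda_I$.
\end{proposition}

\begin{proof}
Evaluation at a sheet of $W$ is a linear form $\varpi$ on
$\ft\subset\SR$. On that sheet $\lambda|_W$ equals
$\varpi(\lambda_1,\dots,\lambda_n)$. For general $x\in F$ the variety
$W_x$ is connected, so its $m$ sheets give one nonzero $\fS_n$-orbit of
forms $\varpi$. Let $\fS_\varpi$ be the stabilizer of one of them, and
$\delta$ the number of transpositions that move it. We get a finite
equivariant map
$$
f:W_x\too B\times_{\ft_\CC/\fS_n}\ft_\CC/\fS_\varpi .
$$
Its target is an affine space by Lemma \ref{weyl}. The Jacobian of
$W_x\to B$ has weight $-\sum i\epsilon_i=k(n-k)$. So the Jacobian of $f$
has weight $k(n-k)-\delta$, and $\delta\leq k(n-k)$.

For the opposite inequality, we count the ramification points of
$C_b\to F$ for general $b$. The Jacobian of $\rho$ is a section of the
pullback of $\det(\bigoplus_{i>0}T_i)^{-1}$. So by (c) there are
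$mk(n-k)\kappa$ of them, with multiplicities. None lies over a
prescribed finite subset of $F$.

The forms $\partial_u\lambda$ have no common zero on $C_b\subset A_b$.
So near a ramification point, $\lambda$ cannot descend to a smaller
local cover of $F\times B$. The local monodromy acts on $\ft$ by a
transposition $s$ or trivially. Hence the ramification points are
simple, and each one joins two sheets with $s\varpi\neq\varpi$. There
are $m\delta/\binom n2$ such sheets over each branch point.

The $\lambda_i$ are constant linear combinations of the branches of
$\lambda|_W$, because the orbit of $\varpi$ spans $\ft^*$. So the
discriminant of (\ref{charpoly}) is a holomorphic section of
$K_F^{n(n-1)}$. It is nonzero and vanishes at each branch point.
Therefore
$$
mk(n-k)\kappa\leq n(n-1)\kappa\cdot\frac{m\delta}{n(n-1)},
$$
and $\delta=k(n-k)$.

Thus $f$ has constant Jacobian. Being equivariant, it is an isomorphism.
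So (\ref{gauss}) is the Gaussian multinomial coefficient of the Young
subgroup $\fS_\varpi$. Comparing the coefficients of $t$ and the
degrees, we get $\fS_\varpi=\fS_k\times\fS_{n-k}$. After rescaling,
$\varpi(v)=v_I$ with $|I|=k$.

The monodromy over $F\times B$ preserves the orbit of $\varpi$. If
$n>2$, then $k\neq n-k$, so $-1$ does not preserve this orbit. Hence $q$
factors through $X$. The $a_i$ are holomorphic on $F$ for the same
reason as the discriminant. If $u\neq0$, then $\vartheta(u)$ is nonzero
on $Z\times\{0\}$. By the end of the proof of Lemma \ref{weyl}, some
$\partial_up_j$ is then nonzero at $b=0$. So $da$ is injective at $0$.
\end{proof}

\section{Rigidity theorem}
\label{final}

For general $b$, let $X_b$, $U_b$ and $\wt X_b$ be the smooth projective
curves over $X$ that parametrize, respectively, a root of
(\ref{charpoly}), a set of $k$ roots, and an ordering of the roots. The
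monodromy on a $z$-line is all of $\fS_n$. So Bertini's theorem gives
the following.

\medskip
\noindent$(*)$\quad For any fixed connected cover $X'\to X$, the curve
$X'\times_X\wt X_b$ is irreducible for general $b$.
\medskip

The curve $C_b$ is the normalization of $F\times_XU_b$.

\begin{lemma}
\label{translations}
The cover $F\to X$ is Galois, and its group $\Phi$ is abelian and killed
by $n$. Let $C_b\subset A$ be an embedding in an abelian torsor that
identifies $H^1(A,\QQ)$ with $H_b$. Then $\Phi$ acts on $C_b$ by
translations of $A$, and
$$
\pf(A,C_b)=\beta^N|\Phi|^{N-1}P ,
$$
where $P$ is the Pfaffian of a sublattice of $H^1(X_b,\ZZ)$ of rank $2N$
which is orthogonal to $H^1(X,\ZZ)$.
\end{lemma}

\begin{proof}
The $1$-forms of $A$ restrict to the forms $\partial_u\lambda_I$, which
come from $U_b$. So on each component of $C_b\times_{U_b}C_b$ the two
maps to $A$ differ by a translation, and this translation preserves
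$C_b$. Hence $C_b\to U_b$ is Galois, with a group $\Phi$ of
translations. Applying $(*)$ to the Galois closure of $F\to X$, we see
that $F\to X$ is Galois with the same group.

Let $\wt C$ be the normalization of $F\times_X\wt X_b$. It is connected,
and $\fS_n\times\Phi$ acts on it. Each $I$ with $|I|=k$ gives a
$\Phi$-equivariant map $f_I:\wt C\to C_b\subset A$. Choose an origin in
$A$. The sum of the $f_I$ over the $n$ cyclic shifts of one set $I$ has
zero differential, since $\sum\lambda_i=0$. So it is constant, and
$n\Phi=0$.

As $k$ is prime to $n$, there are integers $c_I$ with $v_1=\sum c_Iv_I$
on $\ft$. The map $f=\sum c_If_I$ pulls back the $1$-forms of $A$ to the
forms $\partial_u\lambda_1$. A transposition fixing the index $1$
changes $f$ by a constant. This constant is zero, because the
transposition has a fixed point on $\wt C$. So $f$ descends to a map
$X_b\to A/\Phi$.

The image of $H^1(A/\Phi,\ZZ)$ in $H^1(X_b,\ZZ)$ is orthogonal to
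$H^1(X,\ZZ)$, again because $\sum\lambda_i=0$. Let $P$ be its Pfaffian.
By (\ref{beta}), on this lattice
$\int_{C_b}=\beta|\Phi|\int_{X_b}$. It has index $|\Phi|$ in
$H^1(A,\ZZ)$, so $|\Phi|\pf(A,C_b)=(\beta|\Phi|)^NP$.
\end{proof}

The lemma remains true, with the same proof, if $X$ is replaced by any
curve between $F$ and $X$.

\begin{proposition}
\label{descent}
After such a replacement, needed only for $n=g=2$, the curve $X$ has
genus $g$, and $F\isom F_X$ over $X$.
\end{proposition}

\begin{proof}
Let $\gamma$ be the genus of $Z$. Lemma \ref{exponents} and the Hurwitz
formula give
$$
(2n-1)(g-1)=D+1-\gamma,\qquad 2\gamma-2\leq\kappa/e=D/n .
$$
So $D\leq2n(g-1)$, that is, $e\geq n^{2g}$. If equality holds, then $q$
is \'etale and $\gamma=g$.

Assume first that $(n,g)\neq(2,2)$. Then $D\geq(2n-1)(g-1)-1>n(g-1)$, so
$e<2n^{2g}$. By (d) and Lemma \ref{translations}, $|\Phi|^{N-1}$ divides
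$n^{2g(N-1)+g}$. The exponent of any prime in $n^g$ is at most $(n-1)g$,
which is smaller than $N-1$. So $|\Phi|$ divides $n^{2g}$, and $e$
divides $2n^{2g}$. Hence $e=n^{2g}$.

Suppose that $X\to Z$ has degree two, with involution $\tau$. Then
$n\geq3$ and $|\Phi|=n^{2g}/2$. The central element $-1$ lifts $\tau$ to
$U_b$, and this lift changes the sign of the forms
$\partial_u\lambda_I$. So $\tau$ changes the sign of the homomorphism
$$
H_1(U_b,\ZZ/n)\too H_1(A_b/\Phi,\ZZ/n)\too\Phi
$$
which classifies $C_b\to U_b$. This homomorphism also factors through
$H_1(U_b,\ZZ/n)\to H_1(X,\ZZ/n)$, which is surjective by $(*)$. Hence
$\Phi$ is a quotient of $H_1(X,\ZZ/n)/(1+\tau)$. For an \'etale double
cover of a curve of genus $g$ we have
$H_1(X,\ZZ)\isom\ZZ^2\oplus\ZZ[\tau]^{2g-2}$. So $|\Phi|\leq4n^{2g-2}$,
which is impossible for $n\geq3$.

Therefore $X=Z$. The cover $F\to X$ is \'etale and abelian, of degree
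$n^{2g}$, with group killed by $n$. So it is $F_X$.

Now let $n=g=2$. Then $X=Z$, $eD=64$ and $2\leq D\leq4$. If $e=16$ we
conclude as before. Otherwise $e=32$, $Z=\PP^1$ and $\Phi=(\ZZ/2)^5$,
and the Hurwitz formula gives six branch points. Then $q$ factors
through the double cover of $\PP^1$ branched at these points. We replace
$X$ by this curve of genus $2$. The map from $F$ to it is \'etale, with
group $(\ZZ/2)^4$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{criterion}]
One direction is Lemma \ref{hitchin}. For the other, take $X$ as in
Proposition \ref{descent}. As $F\to X$ is \'etale, the $a_i$ are
holomorphic on $X$. The map $a:B\to\SH_X$ is equivariant, and its
differential at $0$ is bijective by (a). So $a$ is an isomorphism, and
$W\isom W_X$ by Proposition \ref{spectral}.

Let $M'=\SM^{n,\xi}_X$, and use primes for the objects attached to it.
By Lemma \ref{hitchin} there is an equivariant isomorphism $W\isom W'$
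over an isomorphism $F\times B\isom F'\times B'$; here $B'$ now denotes
$\SH_X$. It takes $\lambda$ to a multiple of $\lambda'$, by Section
\ref{prelim}. Composing with an element of $\CC^*$, we may assume that
it takes $\lambda$ to $\lambda'$. By (\ref{deriv}), the fibers $A_b$ and
$A'_b$ then define the same subspace $H_b\subset H^1(C_b,\QQ)$.

Let $\hat A_b$ be the quotient of $\Pic^1C_b$ by the abelian subvariety
annihilated by $H_b$. The inclusion of $C_b$ in $A_b$ extends to an
isogeny $\hat A_b\to A_b$, of some degree $\nu$. Apply Lemma
\ref{translations} to $\hat A_b$. The lattice appearing there has finite
index in $\Lambda_{a(b)}$, so $P\geq n^g$. By (d),
$$
\beta^Nn^{2g(N-1)+g}=\pf(A_b,C_b)=\nu\pf(\hat A_b,C_b)
\geq\nu\,\beta^Nn^{2g(N-1)+g}.
$$
So $\nu=1$. The same argument applies to $A'_b$.

These constructions are defined over the function field of $B$. They
give a birational map $\psi:M\dashrightarrow M'$ over $B$, which is an
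isomorphism on general fibers and is the identity on $W$. It is the only
such map, because $C_b$ generates $A_b$. Hence it is equivariant.

The form $\psi^*\lambda'-\lambda$ vanishes on $C_b$, and therefore on
$A_b$. So it is pulled back from an open subset of $B$. It vanishes on
$W$, so it is zero, and $\psi^*\omega'=\omega$.

Take a resolution of the graph of $\psi$. It is proper over $M$ and over
$M'$. For either projection, the exceptional divisors are the zeros of
the common pullback of $\omega^N$ and $\omega'^N$. So $\psi$ is an
isomorphism in codimension one. The transform of an ample line bundle on
$M$ is ample on the general fiber of $M'$. Since $\Pic M'=\ZZ$, it is
ample. Thus $M$ and $M'$ are $\Proj$ of the same ring of sections, and
$\psi$ is an isomorphism.
\end{proof}

We can now prove the statements of the introduction.

\begin{proof}[Proof of Theorem \ref{main}]
Choose $k\equiv\pm d\pmod n$ with $1\leq k\leq n/2$. By Proposition
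\ref{transfer}, $M$ is of type $(n,k,g)$. So $M\isom\SM^{n,\xi}_X$ by
Theorem \ref{criterion}. The curve $X$ is unique by
\cite[Theorem 1.1]{BG}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The preimage of an $S^1$-invariant round ball in $B$ is a compact
manifold with boundary, and the action of $\mathbb{R}_{>0}$ identifies
its interior with $M$. By the equivariant Ehresmann theorem, the members
of a smooth connected family are $S^1$-equivariantly diffeomorphic. Both
assertions now follow from Theorem \ref{main}.
\end{proof}

\begin{thebibliography}{BCGT}

\bibitem[Ba]{Ba} D. Baraglia,
\textit{Classification of the automorphism and isometry groups of Higgs
bundle moduli spaces}, Proc. London Math. Soc. \textbf{112} (2016),
827--854.

\bibitem[Be]{Be} A. Beilinson,
\textit{A remark on primitive cycles and the Radon transform},
arXiv:1011.2446.

\bibitem[BCGT]{BCGT} O. Biquard, B. Collier, O. Garc\'{\i}a-Prada and
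D. Toledo, \textit{Arakelov--Milnor inequalities and maximal variations
of Hodge structure}, arXiv:2101.02759.

\bibitem[BG]{BG} I. Biswas and T. L. G\'omez,
\textit{A Torelli theorem for the moduli space of Higgs bundles on a
curve}, Q. J. Math. \textbf{54} (2003), 159--169.

\bibitem[BGH]{BGH} I. Biswas, T. L. G\'omez and N. Hoffmann,
\textit{Torelli theorem for the Deligne--Hitchin moduli space, II},
arXiv:1202.6518.

\bibitem[BGL]{BGL} I. Biswas, T. L. G\'omez and M. Logares,
\textit{Integrable systems and Torelli theorems for the moduli spaces of
parabolic bundles and parabolic Higgs bundles}, arXiv:1411.5040.

\bibitem[Bo]{Bo} N. Bourbaki,
\textit{Groupes et alg\`ebres de Lie}, Chapitres IV--VI, Hermann, 1968.

\bibitem[Br]{Br} J.-L. Brylinski,
\textit{Transformations canoniques, dualit\'e projective, th\'eorie de
Lefschetz, transformations de Fourier et sommes trigonom\'etriques},
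Ast\'erisque \textbf{140--141} (1986), 3--134.

\bibitem[Ce]{Ce} S. Cecotti,
\textit{Direct and inverse problems in special geometry},
arXiv:2312.02536.

\bibitem[De]{De} P. Deligne, \textit{Th\'eorie de Hodge II},
Publ. Math. I.H.E.S. \textbf{40} (1971), 5--57.

\bibitem[Ha]{Ha} T. Hausel,
\textit{Enhanced mirror symmetry for Langlands dual Hitchin systems},
arXiv:2112.09455.

\bibitem[HH]{HH} T. Hausel and N. Hitchin,
\textit{Very stable Higgs bundles, equivariant multiplicity and mirror
symmetry}, Invent. Math. \textbf{228} (2022), 893--989.

\bibitem[HK]{HK} F. Hirzebruch and K. Kodaira,
\textit{On the complex projective spaces},
J. Math. Pures Appl. \textbf{36} (1957), 201--216.

\bibitem[Hi1]{Hi1} N. Hitchin,
\textit{The self-duality equations on a Riemann surface},
Proc. London Math. Soc. \textbf{55} (1987), 59--126.

\bibitem[Hi2]{Hi2} N. Hitchin,
\textit{Stable bundles and integrable systems},
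Duke Math. J. \textbf{54} (1987), 91--114.

\bibitem[Hu]{Hu} J. Hurtubise,
\textit{Integrable systems and algebraic surfaces},
Duke Math. J. \textbf{83} (1996), 19--50.

\bibitem[HM]{HM} J. Hurtubise and E. Markman,
\textit{Rank 2 integrable systems of Prym varieties},
Adv. Theor. Math. Phys. \textbf{2} (1998), 633--695.

\bibitem[Ka]{Ka} N. Katz, \textit{Moments, monodromy, and perversity},
Ann. of Math. Studies \textbf{159}, Princeton, 2005.

\bibitem[Ma]{Ma} D. Matsushita,
\textit{Higher direct images of dualizing sheaves of Lagrangian
fibrations}, Amer. J. Math. \textbf{127} (2005), 243--259.

\bibitem[MN]{MN} D. Mumford and P. E. Newstead,
\textit{Periods of a moduli space of bundles on curves},
Amer. J. Math. \textbf{90} (1968), 1200--1208.

\bibitem[NR]{NR} M. S. Narasimhan and S. Ramanan,
\textit{Deformations of the moduli space of vector bundles over an
algebraic curve}, Ann. of Math. \textbf{101} (1975), 391--417.

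\bibitem[No]{No} S. P. Novikov,
\textit{Topological invariance of rational classes of Pontrjagin},
Dokl. Akad. Nauk SSSR \textbf{163} (1965), 298--300.

\bibitem[Sa]{Sa} K. Saito,
\textit{On a linear structure of the quotient variety by a finite
reflexion group}, Publ. RIMS \textbf{29} (1993), 535--579.

\bibitem[Sc]{Sc} C. Schnell,
\textit{Hodge theory and Lagrangian fibrations on holomorphic symplectic
manifolds}, arXiv:2303.05364.

\bibitem[Si]{Si} C. Simpson, \textit{Higgs bundles and local systems},
Publ. Math. I.H.E.S. \textbf{75} (1992), 5--95.

\bibitem[Ya]{Ya} S.-T. Yau,
\textit{Calabi's conjecture and some new results in algebraic geometry},
Proc. Nat. Acad. Sci. U.S.A. \textbf{74} (1977), 1798--1799.

\end{thebibliography}
\end{document}
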